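\documentclass[12pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\Gad}{G_{\mathrm{ad}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\str}{\operatorname{str}}
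\newcommand{\val}{\operatorname{val}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\Sp}{\mathsf{Sp}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}
\title[Saturation of tensor products]
{On the saturation of tensor products \\ in simply laced type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_1,\dots,\lambda_s$ be dominant weights in type $E_6$,
$E_7$ or $E_8$ whose sum lies in the root lattice, and suppose that
the product of the modules $V(N\lambda_i)$ has an invariant for some
$N\ge1$. We show that the product of the $V(\lambda_i)$ contains the
trivial module, the adjoint module or, in type $E_8$, the module of
dimension $3875$. Thus the saturation conjecture holds up to an error
which depends neither on the weights nor on their number. The same
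argument proves new cases of saturation with no error.
\end{abstract}
\maketitle

\parskip=2pt

\section*{Introduction}\noindent
Consider a simply connected complex semisimple group $G$ and a tensor
product $M=V(\lambda_1)\otimes\cdots\otimes V(\lambda_s)$ of simple
$G$-modules. The image of the enveloping algebra in
$\operatorname{End}(M)$ is determined by the set of highest weights
which occur in $M$. Doty, Giaquinto and Sullivan \cite{DGS} call $M$
saturated if every dominant weight of $M$ belongs to this set. The
image is then a generalized Schur algebra, for which they give
generators and relations. They conjecture that the tensor powers of
minuscule modules are saturated (see \ref{ex:minuscule}).

Behind this lies the problem of finding the highest weights of $M$ in
general. If one is allowed to dilate all the weights, the answer is
given by a known system of linear inequalities; see \cite{Kumar}. What
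happens without dilation is the subject of the saturation conjecture,
stated for $s=3$ by Kapovich and Millson \cite{KM06}.

\begin{conj*}
Let $G$ be simply laced, and let $\lambda_1+\cdots+\lambda_s$ lie in
the root lattice. If $V(N\lambda_1)\otimes\cdots\otimes V(N\lambda_s)$
has a nonzero invariant for some $N\ge1$, then so does
$V(\lambda_1)\otimes\cdots\otimes V(\lambda_s)$.
\end{conj*}

\noindent
In type $A$ this is the theorem of Knutson and Tao \cite{KT}. For three
factors it was proved for $\Spin(8)$ in \cite{KKM}, for $\Spin(10)$ and
$\Spin(12)$ in \cite{Kiers}, and for all $\Spin(2n)$ in the recent
preprint \cite{OAI}. In types $E_6$, $E_7$, $E_8$, Kapovich and Millson
\cite{KM08} obtain an invariant after multiplying the weights by $36$,
$144$, $3600$ respectively. Results of that kind give no information
about $M$ itself.

Our main results are Theorem \ref{thm:main} and Corollaries
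\ref{cor:E} and \ref{cor:near}, which concern $M$. Under the hypotheses
of the conjecture, $M$ contains a simple module of dimension
\[
1 \text{ or } 78 \quad (E_6),\qquad
1 \text{ or } 133 \quad (E_7),\qquad
1,\ 248 \text{ or } 3875 \quad (E_8).
\]
It follows that every highest weight predicted by the conjecture lies
within one root of a highest weight which does occur, or within two
orthogonal roots in type $E_8$. The weights may be singular, and $s$ is
arbitrary. For a fixed $s$, finite generation shows that some finite
list of modules would do, but it does not produce the list.

We do not prove the conjecture in type $E$. Remark \ref{rmk:loss}
identifies the one step at which the argument loses anything. When
that step is not needed the result is exact. In this way we prove the
conjecture for $\Spin(2n)$, with any number of factors, when one factor
is a half-spin module (Corollary \ref{cor:spin}). We also show that a
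product of three simple $E_6$-modules which has an invariant after
dilation, and on which the center acts nontrivially, contains a
$27$-dimensional module (Theorem \ref{thm:three}).

The proof attaches to $M$ a principal bundle on the projective line,
whose splitting type is a highest weight of $M$
(\S\ref{sec:hecke}). Unlike the set of highest weights, this type is
easy to compare with its analogue for a subgroup. A valuation argument
(\S\ref{sec:reducible}) shows that whenever the type is larger than
expected, the problem comes from a proper subgroup of maximal rank.
Induction on subgroups then gives the bounds (\S\ref{sec:main}).

The construction of invariants from theta divisors goes back to Belkale
\cite{Belkale} in type $A$. Subsystems of maximal rank appear as the
obstruction to saturation in \cite{KM08} and \cite{OAI}, where the
method is that of paths. The valuation in \S\ref{sec:reducible} is of
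the kind constructed by Caldero \cite{Caldero} and Manon \cite{Manon}.
One computation with quiver varieties is deferred to
Appendix~\ref{app:three}.

\section{Basic notation}\label{sec:notation}\noindent
The induction passes through subsystems, so we allow root systems which
are reducible and do not span the ambient space.

\subsection{Root systems}
Let $\Phi$ be a simply laced root system in a Euclidean space $\fa$,
with $(\alpha,\alpha)=2$ for all roots $\alpha$. Let $W$ be its Weyl
group and $Q=\Z\Phi$. A \emph{weight} is a vector $\lambda\in\fa$ with
$(\lambda,\Phi)\subset\Z$. The \emph{central part} $x^0$ of $x\in\fa$
is its orthogonal projection to $\Phi^\perp$.

Let $G$ be the simply connected semisimple group with root system
$\Phi$, let $\g$ be its Lie algebra, and let $\Gad$ be the adjoint
group. Write $V(\lambda)$ for the simple $G$-module with extremal
weight $\lambda-\lambda^0$. Thus $V(-\lambda)=V(\lambda)^*$. By means
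of the inner product, $\lambda$ also defines a cocharacter
$z\mapsto z^\lambda$ of the maximal torus of $\Gad$.

\subsection{Tuples}
For a tuple of weights $\bl=(\lambda_1,\dots,\lambda_s)$ put
$V(\bl)=\bigotimes_iV(\lambda_i)$. The \emph{class} of $\bl$ is the
coset $\sum_i\lambda_i+Q$. Its shortest vectors form one $W$-orbit, and
we write $b=b_\Phi(\bl)$ for any of them. On each irreducible component
of $\Phi$, the projection of $b$ is zero or minuscule. For every $x$ in
the class, $|x|^2-|b|^2$ is a nonnegative even integer.

\subsection{Sums of orbits}\label{orbits}
Let $K\subset G$ be a compact form, with Lie algebra $\fk$. It acts on
$\fp=\sqrt{-1}\,\fk\oplus\Phi^\perp$, and we regard $\fa$ as a subspace
of $\fp$. Let $\cO(x)$ be the orbit of $x\in\fa$, and put
\[
\Sigma_\Phi(\bl)=\fa\cap\bigl(\cO(\lambda_1)+\cdots+\cO(\lambda_s)\bigr).
\]
This set is compact and $W$-stable, and all its points have central
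part $b^0$. We say that $\bl$ is \emph{semistable} if
$b^0\in\Sigma_\Phi(\bl)$, and \emph{admissible} if $\Sigma_\Phi(\bl)$
meets the convex hull $\Conv(Wb)$. A semistable tuple is admissible,
since $b^0$ is the barycenter of $Wb$. A tuple is semistable if and only
if its projection to each irreducible component is.

By the Kempf--Ness theorem, $\bl$ is semistable if and only if
$V(N\bl)^G\ne0$ for some $N\ge1$; see \cite[Chapter 8]{MFK} or
\cite{Kumar}.

\subsection{Subsystems}
A subsystem $\Psi\subset\Phi$ is \emph{closed} if
$\Psi=\Phi\cap\Z\Psi$, and is a \emph{Levi} subsystem if
$\Psi=\Phi\cap\R\Psi$. A \emph{$\Psi$-form} of $\bl$ is a tuple
$\bl'=(w_1\lambda_1,\dots,w_s\lambda_s)$ with $w_i\in W$, regarded as a
tuple of weights for $\Psi$. Its class is contained in the class of
$\bl$. If $\Psi\subset\Psi'$ then
$\Sigma_\Psi(\bl')\subset\Sigma_{\Psi'}(\bl')$.

\section{Hecke modifications}\label{sec:hecke}\noindent
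In this section we construct a distinguished simple constituent of
$V(\bl)$.

\subsection{The generic type}\label{generic}
Choose distinct points $p_1,\dots,p_s\in\PP^1$, with local coordinates
$z_i$, and elements $k_1,\dots,k_s\in\Gad$. Let $E(k,p)$ be the
$\Gad$-bundle obtained from the trivial one by replacing the standard
frame near $p_i$ by the frame $k_iz_i^{-\lambda_i}$, for each $i$. It
depends only on the image of $k$ in $X=\prod_iG/P_i$, where $P_i$ is
the parabolic subgroup whose roots are the $\alpha$ with
$(\alpha,\lambda_i)\ge0$.

By Grothendieck's theorem, $E(k,p)$ is induced from $\cO_{\PP^1}(1)$ by
a cocharacter, unique up to $W$. Adding $b^0$ to it, we obtain an
element of the class of $\bl$, called the \emph{type} of $E(k,p)$. For
example, the type is $\sum_i\lambda_i$ if all $k_i=1$. Under
specialization the dominant representative of the type can only go up
in the dominance order, so its length cannot decrease. In particular,
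triviality is an open condition.

Let $\eta_\Phi(\bl)$ be the type for general $(k,p)$, and define the
\emph{defect}
\[
\delta_\Phi(\bl)=\tfrac12\bigl(|\eta_\Phi(\bl)|^2-|b_\Phi(\bl)|^2\bigr)
\in\Z_{\ge0}.
\]
It is the sum of the defects of the projections of $\bl$ to the
irreducible components of $\Phi$.

\begin{lem}\label{lem:sub}
If $\Psi\subset\Phi$ is closed and $\bl'$ is a $\Psi$-form of $\bl$,
then $|\eta_\Phi(\bl)|\le|\eta_\Psi(\bl')|$.
\end{lem}

\begin{proof}
Let $H\subset\Gad$ be the connected subgroup which contains the maximal
torus and has root system $\Psi$. For $h_i\in H$, the frames
$h_iz_i^{-w_i\lambda_i}$ define an $H$-bundle. For general $h_i$ and
$p_i$ it has type $\eta_\Psi(\bl')$. The induced $\Gad$-bundle has the
same type and is one of the bundles $E(k,p)$.
\end{proof}

For the rest of this section we assume that $\Phi$ is irreducible and
spans $\fa$.

\begin{lem}\label{lem:theta}
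If some $E(k,p)$ is trivial, then $V(\bl)^G\ne0$.
\end{lem}

\begin{proof}
Fix $p$. The class of $\bl$ is $Q$, so the family of $\Gad$-bundles on
$X\times\PP^1$ lifts to $G$. The Picard group of the stack of
$G$-bundles on $\PP^1$ has a generator $\Theta$ with a section whose
zeros are exactly the nontrivial bundles. Moreover,
$\Theta^{2h}=\det R\Gamma(\ad E)^{-1}$, where $h$ is the Coxeter number
\cite{Faltings,KNR}.

At $p_i$ the modification changes the line bundle of the root $\alpha$
by $(\alpha,\lambda_i)\,p_i$, and
$\sum_{\alpha\in\Phi}(\alpha,\lambda_i)\alpha=2h\lambda_i$. Hence
$\Theta^{2h}$ pulls back to $L^{2h}$, where $L$ is the line bundle on
$X$ with $H^0(X,L)=V(\bl)^*$. The Picard group of $X$ has no torsion,
so $\Theta$ pulls back to $L$. We obtain a nonzero section of $L$ with
$G$-stable zero set. Since $G$ is connected and has no nontrivial
characters, this section is invariant.
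\end{proof}

\begin{prop}\label{prop:occurs}
The module $V(\eta_\Phi(\bl))$ is a constituent of $V(\bl)$.
\end{prop}

\begin{proof}
Write $\eta=\eta_\Phi(\bl)$. Choose $E=E(k,p)$ of type $\eta$, and a
coordinate $z$ on $\PP^1$ such that $0$ is not among the $p_i$. Identify
$E$ with the bundle $E_\eta$ obtained from the trivial bundle by the
single modification $(1/z)^{-\eta}$ at $\infty$. The standard frame of
$E$ at $0$ becomes a frame $\gamma(z)\in\Gad[[z]]$ of $E_\eta$.

For $c\in\C$, modify $E_\eta$ at $0$ by the frame
$\gamma(cz)\gamma(0)^{-1}z^{\eta}$. For $c=0$ the result is trivial. It
is therefore trivial for some $c\ne0$. Rescaling $z$ shows that it is
trivial for $c=1$. But for $c=1$ it is one of the bundles attached to
the tuple $(\lambda_1,\dots,\lambda_s,-\eta)$. By Lemma
\ref{lem:theta}, $V(\bl)\otimes V(\eta)^*$ has a nonzero invariant.
\end{proof}

The converse of Lemma \ref{lem:theta} also holds.

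\begin{prop}\label{prop:converse}
If $V(\bl)^G\ne0$, then $\eta_\Phi(\bl)=0$.
\end{prop}

\begin{proof}
The case $s=3$ is proved in Appendix~\ref{app:three}, and smaller $s$
reduce to it by adding zero weights. Let $s\ge4$. Choose $\kappa$ such
that the tuples $(\lambda_1,\lambda_2,-\kappa)$ and
$(\kappa,\lambda_3,\dots,\lambda_s)$ both have invariants. By induction
each of them gives a trivial bundle, for suitable points and suitable
$k_i$. We may assume that the point carrying $\mp\kappa$ is $0$, that
its element of $\Gad$ is $1$, and that the other points are finite.

Consider the family of curves $C_t=\{xy=t\}\subset\PP^1\times\PP^1$.
Define a bundle on its total space by the frames
\[
1 \text{ on } \{x\ne0\},\qquad
t^\kappa \text{ on } \{y\ne0\},\qquad
x^\kappa=t^\kappa y^{-\kappa} \text{ on } \{x,y\ne\infty\}.
\]
Restrict to small $t$. In the first frame, modify along $x=p_i$ by the
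data of the first tuple, for $i=1,2$. In the second frame, modify along
$y=p_i$ by the data of the second tuple, for $i\ge3$. On the two
components of $C_0$ we recover the two trivial bundles. So the bundle
on $C_0$ is trivial, and $H^1(C_t,\ad E)=0$ for general $t$.

For $t\ne0$ the bundle on $C_t\simeq\PP^1$ is one of those attached to
$\bl$, with elements $k_1,k_2,t^\kappa k_3,\dots,t^\kappa k_s$. For
general $t$, its type $\eta$ therefore satisfies $|(\eta,\alpha)|\le1$
for all roots $\alpha$. As $\eta\in Q$, it follows that $\eta=0$.
\end{proof}

\section{Reducible sums}\label{sec:reducible}\noindent
We give two ways of passing from $\Phi$ to a proper subsystem. Both
rest on the following observation.

\subsection{}\label{centralizer}
Let $A_i\in\cO(\lambda_i)$ have their sum in $\cO(x)$, and suppose that
all the $A_i$ are fixed by a noncentral element $g\in K$. After
conjugation, $g$ lies in the maximal torus. The roots which are trivial
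on $g$ form a proper closed subsystem $\Psi$. Each of
$A_1,\dots,A_s,\sum_iA_i$ is conjugate to an element of $\fa$ under the
identity component of the centralizer of $g$. Hence there is a
$\Psi$-form $\bl'$ of $\bl$ such that $\Sigma_\Psi(\bl')$ meets $Wx$.

If the $A_i$ all commute with a nonzero element of $\fk$, the same
conclusion holds with $\Psi$ a proper Levi subsystem.

\begin{lem}\label{lem:wall}
Let $x\in\Sigma_\Phi(\bl)$, and let $y\in\fa$ have the same central
part as $x$. If $y\notin\Sigma_\Phi(\bl)$, then there are a proper Levi
subsystem $\Psi$ and a $\Psi$-form $\bl'$ such that $\Sigma_\Psi(\bl')$
contains a $W$-conjugate of a point of the segment $[x,y]$.
\end{lem}

\begin{proof}
Let $u$ be the last point of the segment which lies in
$\Sigma_\Phi(\bl)$, and write $u=\sum_iA_i$ with
$A_i\in\cO(\lambda_i)$. The sum map
$\prod_i\cO(\lambda_i)\to u+\sqrt{-1}\,\fk$ is not a submersion at
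$(A_i)$, since its image contains no neighborhood of $u$. So some
nonzero element of $\sqrt{-1}\,\fk$ is orthogonal to every $[\fk,A_i]$.
This element commutes with every $A_i$, and \ref{centralizer} applies.
\end{proof}

\subsection{Crystals}\label{crystals}
For the second reduction we need some facts about the dual canonical
basis. Assume that $\Phi$ spans $\fa$. For dominant $\kappa$, let
$B(\kappa)$ be the crystal of $V(\kappa)$, and let $c^*\in V(\kappa)^*$
be the basis element indexed by $c\in B(\kappa)$. Fix a reduced word
for the longest element of $W$, of length $l$, and let
$\str(c)\in\Z^l$ be the corresponding string parameter.

(a) The map $\str$ is a bijection from $B(\kappa)$ onto the integral
points of a polytope $\Delta(\kappa)$, and
$\Delta(N\kappa)=N\Delta(\kappa)$ \cite{Littelmann,BZ}. There is an
injection $B(\kappa)\to B(N\kappa)$ which multiplies $\wt$, $\str$ and
all the functions $\varepsilon_j$ by $N$ \cite{Kashiwara}.

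(b) In the algebra $\bigoplus_\kappa V(\kappa)^*$, a product
$c_1^*c_2^*$ is a nonzero multiple of the basis element with parameter
$\str(c_1)+\str(c_2)$, plus terms with lexicographically smaller
parameters \cite{Caldero}.

(c) Call $\mathbf c=(c_1,\dots,c_s)\in\prod_iB(\lambda_i)$
\emph{invariant} if $\sum_i\wt c_i=0$ and
\[
\varepsilon_j(c_i)\le(\alpha_j,\ \wt c_1+\cdots+\wt c_{i-1})
\]
for all $i$ and all simple roots $\alpha_j$. These are the trivial
components of the tensor product of the crystals. The invariants in
$V(\bl)^*$ have a basis indexed by the invariant tuples, namely a
subset of the dual canonical basis of $V(\bl)^*$
\cite[27.2.6, 27.3]{Lusztig}.

(d) The basis element indexed by $\mathbf c$ in (c) is
$c_1^*\otimes\cdots\otimes c_s^*$ plus pure tensors of basis elements
with a smaller value of
\[
\sigma(\mathbf c)=\pm\sum_{i=1}^s(2\rho,\ \wt c_1+\cdots+\wt c_i).
\]
Here $2\rho$ is the sum of the positive roots, and the sign is fixed by
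the choice of coproduct. This follows by iterating the triangularity in
\cite[27.3.2]{Lusztig} and dualizing.

\begin{prop}\label{prop:valuation}
Suppose that $\Phi$ spans $\fa$, and that $\bl$ is semistable with
class $Q$. If $V(\bl)^G=0$, then there are $A_i\in\cO(\lambda_i)$ with
$\sum_iA_i=0$ which are all fixed by a noncentral element of $K$.
\end{prop}

\begin{proof}
We may take the $\lambda_i$ dominant. Suppose that no such $A_i$ exist.
We will construct an invariant.

Let $X$ and $L$ be as in \S\ref{sec:hecke}, and put $R_N=H^0(X,L^N)^G$
and $Y=\operatorname{Proj}\bigoplus_NR_N$. Every closed orbit in the
semistable locus of $X$ contains a zero $(A_i)$ of the moment map. The
stabilizer of that point in $G$ is the complexification of its
stabilizer in $K$. By assumption it is the center of $G$, which acts
trivially on $L$ because $\sum_i\lambda_i\in Q$. By Kempf's descent
lemma \cite[Th\'eor\`eme 2.3]{DN}, $L$ descends to an ample line bundle
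$\cL$ on $Y$. Choose $N$ so large that $R_N$ generates $\cL^N$ and
$R_{N+1}$ generates $\cL^{N+1}$.

For a nonzero $f\in V(n\bl)^*$, let $\val(f)\in\Z^{1+sl}$ be the
lexicographically largest of the vectors
\[
\bigl(\sigma(\mathbf c),\ \str(c_1),\dots,\str(c_s)\bigr)
\]
for which $c_1^*\otimes\cdots\otimes c_s^*$ occurs in $f$. By
\ref{crystals}(b) we have $\val(ff')=\val(f)+\val(f')$. So $-\val$
induces a valuation on the function field of $Y$. Since $Y$ is
projective, this valuation has a center $y\in Y$.

Choose $f\in R_N$ and $f'\in R_{N+1}$ which do not vanish at $y$. Then
$f^{N+1}/(f')^N$ is a unit at $y$, so $(N+1)\val(f)=N\val(f')$. Thus
\[
\val(f)=N\bigl(\val(f')-\val(f)\bigr)
\]
is divisible by $N$. By \ref{crystals}(c) and (d), $\val(f)$ is the
vector attached to an invariant tuple $\mathbf c\in\prod_iB(N\lambda_i)$.
Each $\str(c_i)$ is divisible by $N$, so by \ref{crystals}(a) each
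$c_i$ is the image of some $c_i'\in B(\lambda_i)$. The conditions in
\ref{crystals}(c) are homogeneous, and hence $(c_1',\dots,c_s')$ is
invariant. Therefore $V(\bl)^G\ne0$.
\end{proof}

\section{Main result}\label{sec:main}\noindent
In this section $\Phi$ is irreducible and spans $\fa$. We bound the
defect of an admissible tuple by induction on the number of roots. The
first step is to compare shortest vectors for $\Phi$ and for its
subsystems.

\subsection{}\label{BdS}
Up to conjugacy, each maximal proper closed subsystem $\Psi$ of full
rank comes from a simple root $\alpha_j$ whose coefficient $m$ in the
highest root is prime \cite{BdS}. The lattice $\Z\Psi$ consists of the
elements of $Q$ in which the coefficient of $\alpha_j$ is divisible by
$m$. There are no such subsystems in type $A$. The others are as
follows, where $D_2=A_1A_1$ and $D_3=A_3$:
\[
\begin{array}{ll}
D_n: & D_aD_{n-a}\quad(2\le a\le n-2);\\
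E_6: & A_5A_1,\ \ A_2A_2A_2;\\
E_7: & D_6A_1,\ \ A_7,\ \ A_5A_2;\\
E_8: & D_8,\ \ E_7A_1,\ \ E_6A_2,\ \ A_8,\ \ A_4A_4.
\end{array}
\]

\begin{lem}\label{lem:cosets}
Let $\bl'$ be a $\Psi$-form of $\bl$, and put $b=b_\Phi(\bl)$ and
$b'=b_\Psi(\bl')$.

(a) If $\Psi$ is a Levi subsystem and the projection of $b'$ to
$\Psi^\perp$ lies in $\Conv(Wb)$, then $b'\in Wb$.

(b) Let $\Psi$ be maximal of full rank. If $b\ne0$, then $b'\in Wb$. If
$b=0$, then $b'$ is zero or a root outside $\Psi$.
\end{lem}

\begin{proof}
The class of $\bl'$ is a coset of $\Z\Psi$ in $b+Q$. Since $Wb$ is the
set of shortest vectors of $b+Q$, we have $b'\in Wb$ as soon as this
coset meets $Wb$.

For (a) we use the converse to Mazur's inequality, in the form proved
by Gashi \cite[Theorem 1.1]{Gashi}. It says that, for any weight $\mu$,
a coset of $\Z\Psi$ in $\mu+Q$ contains a weight of $V(\mu)$ if its
projection to $\Psi^\perp$ lies in the projection of $\Conv(W\mu)$.
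Take $\mu=b$. The weights of $V(b)$ are the elements of $Wb$, so (a)
follows.

For (b), consider the weights of $V(b)$ if $b\ne0$, and those of $\g$
if $b=0$. Any two are joined by a chain of weights with successive
differences equal to simple roots, up to sign. Two of them differ by
the highest root. So they meet each of the $m$ cosets of $\Z\Psi$ in
$b+Q$.
\end{proof}

\begin{prop}\label{prop:reduction}
Let $\bl$ be admissible, with $\delta_\Phi(\bl)>0$. Then there is a
proper subsystem $\Psi$, either Levi or maximal of full rank, and a
semistable $\Psi$-form $\bl'$ of $\bl$, for which one of the following
holds.

(i) $b_\Psi(\bl')\in Wb_\Phi(\bl)$ and
$\delta_\Phi(\bl)\le\delta_\Psi(\bl')$.

(ii) $b_\Phi(\bl)=0$, $\Psi$ has full rank, $b_\Psi(\bl')$ is a root
outside $\Psi$, and $\delta_\Phi(\bl)\le\delta_\Psi(\bl')+1$.
\end{prop}

\begin{proof}
The inequalities follow from Lemma \ref{lem:sub} and the statements
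about $b_\Psi(\bl')$. Put $b=b_\Phi(\bl)$ and $\mathcal C=\Conv(Wb)$.

Suppose first that $\Sigma_\Psi(\bl')$ meets $\mathcal C$ for some
proper Levi subsystem $\Psi$ and some $\Psi$-form $\bl'$. Choose $\Psi$
minimal with this property, and let
$x\in\Sigma_\Psi(\bl')\cap\mathcal C$. The projection $y$ of $x$ to
$\Psi^\perp$ is the average of $x$ under the Weyl group of $\Psi$, so
$[x,y]\subset\mathcal C$. By Lemma \ref{lem:wall} and the minimality of
$\Psi$, we have $y\in\Sigma_\Psi(\bl')$. Thus $\bl'$ is semistable, and
Lemma \ref{lem:cosets}(a) gives (i).

From now on we assume that
\begin{equation}\label{eq:nolevi}
\Sigma_\Psi(\bl')\cap\mathcal C=\emptyset
\quad\text{for all proper Levi $\Psi$ and all $\Psi$-forms $\bl'$.}
\end{equation}
Apply Lemma \ref{lem:wall} to a segment from a point of
$\Sigma_\Phi(\bl)\cap\mathcal C$ to $b$. It shows that
$b\in\Sigma_\Phi(\bl)$. So the tuple
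$\bl^+=(\lambda_1,\dots,\lambda_s,-b)$ is semistable, and its class is
$Q$.

We claim that $V(\bl^+)^G=0$. Otherwise, by Proposition
\ref{prop:converse}, some bundle attached to $\bl^+$ is trivial.
Undoing the last modification, we see that some bundle attached to
$\bl$ arises from the trivial bundle by one modification of type $b$.
As $b$ is zero or minuscule, every such modification is given by a
frame $kz^{-b}$ with $k$ constant. So this bundle has type $b$, which
contradicts $\delta_\Phi(\bl)>0$.

By Proposition \ref{prop:valuation} and \ref{centralizer}, there are a
proper closed subsystem $\Psi$ and a $\Psi$-form $\bl'$ such that
$\Sigma_\Psi(\bl')$ contains some $wb$, $w\in W$. By \eqref{eq:nolevi},
$\Psi$ has full rank, and we may enlarge it to be maximal. Now apply
Lemma \ref{lem:wall}, for $\Psi$, to the segment
$[wb,0]\subset\mathcal C$. A proper Levi subsystem of $\Psi$ is
contained in a proper Levi subsystem of $\Phi$. So \eqref{eq:nolevi}
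forces $0\in\Sigma_\Psi(\bl')$, and $\bl'$ is semistable. Lemma
\ref{lem:cosets}(b) gives (i) or (ii).
\end{proof}

In type $D_n$ we use the standard coordinates. We call a class
\emph{trivial}, \emph{vector} or \emph{spin} according as its shortest
vectors are $0$, the $\pm e_i$, or have all coordinates $\pm\frac12$.

\begin{thm}\label{thm:main}
Let $\Phi$ be irreducible and simply laced, and let $\bl$ be an
admissible tuple of any length. Then $V(\bl)$ has a constituent
$V(\eta)$ with
\[
|\eta|^2\le|b_\Phi(\bl)|^2+2d,
\]
where $d$ is given by the following table. More precisely,
$\delta_\Phi(\bl)\le d$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c}
\text{type} & \text{class} & d\\ \hline
A_n & \text{any} & 0\\
D_n & \text{spin} & 0\\
D_n & \text{vector} & \lfloor (n-2)/3\rfloor\\
D_n & \text{trivial} & \lfloor (n-1)/3\rfloor\\
E_6,\ E_7 & \text{any} & 1\\
E_8 & \text{trivial} & 2
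\end{array}
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:occurs} it suffices to bound the defect. We
argue by induction on $|\Phi|$. We may assume that the defect is
positive, and take $\Psi$ and $\bl'$ as in Proposition
\ref{prop:reduction}. The projections of $\bl'$ to the components of
$\Psi$ are semistable, so the theorem applies to them.

\emph{Type $A$.} Here $\Psi$ is a Levi subsystem, case (i) holds, and
all components of $\Psi$ have type $A$. So the defect is $0$. In what
follows, components of type $A$ contribute nothing. In particular the
entries of the table for $D_n$ are valid for $n=2,3$.

\emph{Type $D_n$, $n\ge4$.} Either $\Psi=D_aD_{n-a}$, or $\Psi$ is a
Levi subsystem. In the second case its components have type $A$, apart
from at most one coordinate subsystem $D_k$ with $k<n$.

If the class is spin, then (i) holds, so all coordinates of
$b_\Psi(\bl')$ are $\pm\frac12$. Each coordinate subsystem $D_k$ of
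$\Psi$ then carries a spin class, and the defect is $0$.

If the class is vector, then again (i) holds. A Levi subsystem
contributes at most $\lfloor(k-1)/3\rfloor\le\lfloor(n-2)/3\rfloor$. In
$D_aD_{n-a}$ one factor carries the vector class, say the first, and
the other carries the trivial class. The contribution is at most
$\lfloor(a-2)/3\rfloor+\lfloor(n-a-1)/3\rfloor\le\lfloor(n-2)/3\rfloor$.

If the class is trivial and (i) holds, all factors carry the trivial
class, and their contributions add up to at most
$\lfloor(n-1)/3\rfloor$. In case (ii) both factors of $D_aD_{n-a}$
carry the vector class, and
\[
\delta_\Phi(\bl)\le1+\lfloor(a-2)/3\rfloor+\lfloor(n-a-2)/3\rfloor
\le\lfloor(n-1)/3\rfloor .
\]

Thus, whatever the class, the defect is at most $1$ for $D_4$, $D_5$,
$D_6$, and at most $2$ for $D_7$, $D_8$. In the remaining types, $\Psi$
has at most one component which is not of type $A$.

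\emph{Type $E_6$.} In case (i) that component is $D_4$ or $D_5$, and it
contributes at most $1$. In case (ii) all components have type $A$, so
the defect is at most $1$.

\emph{Type $E_7$.} In case (i) that component is $D_4$, $D_5$, $D_6$ or
$E_6$, and it contributes at most $1$. In case (ii) only $\Psi=D_6A_1$
needs attention. The roots outside $D_6A_1$ project to half-spin
weights of $D_6$. So $\delta_\Psi(\bl')=0$, and the defect is at most
$1$.

\emph{Type $E_8$.} In case (i) that component is $E_6$, $E_7$ or $D_k$
with $k\le8$, and it contributes at most $2$. In case (ii) we have
$\delta_\Psi(\bl')\le1$ for $E_7A_1$ and $E_6A_2$, and
$\delta_\Psi(\bl')=0$ for $A_8$ and $A_4A_4$. We also have
$\delta_\Psi(\bl')=0$ for $D_8$, because the roots outside $D_8$ are
half-spin weights. So the defect is at most $2$.
\end{proof}

\begin{cor}\label{cor:E}
Let $G$ have type $E_6$, $E_7$ or $E_8$. Suppose that
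$\lambda_1+\cdots+\lambda_s\in Q$ and that $V(N\bl)^G\ne0$ for some
$N\ge1$. Then $V(\bl)$ contains the trivial module, the adjoint module
or, in type $E_8$ only, the simple module of dimension $3875$.
\end{cor}

\begin{proof}
The tuple is semistable and $b=0$. The elements of $Q$ of square length
at most $2$ are $0$ and the roots. In type $E_8$ the elements of square
length $4$ form one $W$-orbit, and they are the extremal weights of the
module of dimension $3875$.
\end{proof}

\begin{cor}\label{cor:near}
Let $G$ have type $E_6$, $E_7$ or $E_8$. Let
$\nu\in\lambda_1+\cdots+\lambda_s+Q$ be dominant, and suppose that
$V(N\nu)$ occurs in $V(N\bl)$ for some $N\ge1$. Then $V(\bl)$ has a
constituent of highest weight $\nu'$, where $\nu'-\nu$ is zero, a root
or, in type $E_8$ only, a sum of two orthogonal roots.
\end{cor}

\begin{proof}
By Corollary \ref{cor:E}, one of the modules $V(\eta)$ listed there
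occurs in $V(\bl)\otimes V(\nu)^*$. So $V(\bl)$ and
$V(\nu)\otimes V(\eta)$ have a common constituent. If $\nu'$ is its
highest weight, then $\nu'-\nu$ is a weight of $V(\eta)$.
\end{proof}

\begin{cor}\label{cor:spin}
The saturation conjecture holds for $\Spin(2n)$, with any number of
factors, whenever one of the factors is a half-spin module.
\end{cor}

\begin{proof}
Let $(\lambda_1,\dots,\lambda_s,\omega)$ be semistable with class $Q$,
where $\omega$ is a half-spin weight. Then $-\omega$ is a shortest
vector of the class of $\bl=(\lambda_1,\dots,\lambda_s)$, and it lies
in $\Sigma_\Phi(\bl)$. So $\bl$ is admissible, and $V(-\omega)$ occurs
in $V(\bl)$ by Theorem \ref{thm:main}.
\end{proof}

\begin{remark}\label{rmk:loss}
The defect can grow only in case (ii) of Proposition
\ref{prop:reduction}. There a general bundle for the subgroup has
nonzero type for topological reasons. To prove the conjecture one would
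have to show that this type drops when the flags leave the subgroup. We
have not been able to do this.
\end{remark}

\section{The case of three factors}\noindent
For $s=3$ the known cases of the conjecture in type $D$ can be fed into
the induction. They say that a semistable triple with class $Q$ has an
invariant. This is \cite[Theorem 5.3]{KKM} for $D_4$,
\cite[Theorem 1.3]{Kiers} for $D_5$ and $D_6$, and
\cite[Theorem 1.1]{OAI} for all $D_n$. The preprint \cite{OAI} is
needed below only for $D_n$ with $n\ge7$.

\begin{thm}\label{thm:three}
Let $\bl$ be an admissible triple. Suppose that $\Phi$ has type $D_n$,
or that $\Phi$ has type $E_6$ and the class of $\bl$ is not $Q$. Then
$\delta_\Phi(\bl)=0$, so $V(b_\Phi(\bl))$ occurs in $V(\bl)$.

In particular, in types $D_n$ and $E_6$ the saturation conjecture holds
for four factors of which one is minuscule.
\end{thm}

\begin{proof}
Consider type $D_n$. If the class is $Q$, then $\bl$ is semistable. It
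has an invariant by the results just quoted, and Proposition
\ref{prop:converse} gives $\delta_\Phi(\bl)=0$. For the other classes
only case (i) of Proposition \ref{prop:reduction} can occur. The
components of $\Psi$ have type $A$, or type $D_k$ with $k<n$, and we
conclude by induction on $n$.

In type $E_6$, with class different from $Q$, again only case (i) can
occur. The components of $\Psi$ have type $A$, $D_4$ or $D_5$, so their
defects vanish. The last assertion follows as in Corollary
\ref{cor:spin}.
\end{proof}

\section{Examples}\noindent
We end with two familiar situations, and with an example showing what
happens outside the simply laced case.

\subsection{Type $A$}
Here $d=0$ for every class. For the class $Q$, Theorem \ref{thm:main}
is the theorem of Knutson and Tao \cite{KT}, which has not been used in
the proof. For the other classes it says that a product which has an
invariant after dilation contains an exterior power of the natural
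module.

\subsection{Tensor powers of minuscule modules}\label{ex:minuscule}
Let $G$ be simply laced and let $\omega$ be minuscule. A dominant
weight $\nu$ of $V(\omega)^{\otimes r}$ is a sum
$w_1\omega+\cdots+w_r\omega$. The bundle attached to the tuple
$(w_1\omega,\dots,w_r\omega,-\nu)$, with all $k_i=1$, is trivial. By
Lemma \ref{lem:theta}, $V(\nu)$ occurs in $V(\omega)^{\otimes r}$.

Together with the cases of types $B$ and $C$ recorded in \cite{DGS},
this confirms the conjecture made there. We claim no novelty for this
fact: it also follows from the Parthasarathy--Ranga Rao--Varadarajan
theorem of Kumar and Mathieu; compare \cite{Haines}.

\subsection{Type $C_n$}
Let $G=\Sp(2n)$, with fundamental weights $\varpi_j=e_1+\cdots+e_j$ and
$\varpi_0=0$. One has
\[
V(\varpi_n)\otimes V(\varpi_n)=\bigoplus_{j=0}^nV(2\varpi_j).
\]
Take $\bl=(\varpi_n,\varpi_n,\varpi_k)$ with $k$ even, so that the sum
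of the weights lies in the root lattice. The tuple $2\bl$ is the sum of
$(\varpi_n,\varpi_n,2\varpi_k)$ and $(\varpi_n,\varpi_n,0)$, so it has
an invariant.

Every highest weight of $V(2\varpi_j)\otimes V(\varpi_k)$ is at least
as long as $2\varpi_j-\varpi_k$, which has $k$ odd coordinates. For
$k\ge6$, therefore, $V(\bl)$ contains neither the trivial nor the
adjoint module. The smallest constituent moves arbitrarily far from the
origin as $k$ grows.

\appendix
\section{Three points}\label{app:three}\noindent
This appendix supplies the case $s=3$ of Proposition
\ref{prop:converse}. Let $\lambda,\mu,\nu$ be dominant, and suppose
that $V(\nu)$ occurs in $V(\lambda)\otimes V(\mu)$. Put
\[
\kappa=\nu-\mu,\qquad \beta=\lambda-\kappa,\qquad
\mu_j=(\mu,\alpha_j),\qquad r=\tfrac12(|\lambda|^2-|\kappa|^2).
\]
Attach the weights $\lambda,\mu,-\nu$ to the points $0,1,\infty$, with
elements $k,1,1$ of $\Gad$. We must show that the resulting bundle
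$E_k$ is trivial for some $k$.

\subsection{}\label{cell}
The frames of $E_k$ at the three points are $kz^{-\lambda}$,
$(1-z)^{-\mu}$ and $z^{-\nu}$. Multiply them all by $(1-z)^\mu$. This
removes the modification at $1$ and changes the frame at $\infty$ to
$z^{-\kappa}$. Hence $E_k$ is trivial if and only if
\[
(1-z)^\mu\,k\,z^{-\lambda}\in z^{-\kappa}\,\Gad[z^{-1}]\,\Gad[[z]].
\]
The right side is a translate of the big cell of the affine
Grassmannian.

The level one line bundle embeds the Schubert variety of $z^{-\lambda}$
in the projective space of a Demazure module $D(\lambda)$. This is a
graded $\g[z]$-module. Its part of degree $0$ is $V(\lambda)$, and
$z^{-\lambda}$ corresponds to the highest weight vector $v_\lambda$.
The part of weight $\kappa$ and degree $r$ is the extremal line which
corresponds to $z^{-\kappa}$. The translated big cell is the set on
which the coordinate $\pi_\kappa$ along this line is nonzero. So $E_k$
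is trivial if and only if
\begin{equation}\label{eq:coef}
\pi_\kappa\bigl((1-z)^\mu\,k\,v_\lambda\bigr)\ne0,
\end{equation}
where $k$ is lifted to $G$.

\subsection{}\label{quiver}
We recall three facts about quiver varieties. Let $\Pi$ be the
preprojective algebra of the Dynkin diagram. Let $I_\lambda$ be the
injective $\Pi$-module whose socle has dimension $(\lambda,\alpha_j)$
at the vertex $j$. Let $P_\mu$ be the projective $\Pi$-module whose top
has dimension $\mu_j$ at the vertex $j$.

(a) The points of Nakajima's Lagrangian variety $\fL(\beta,\lambda)$
are the submodules $U\subset I_\lambda$ of dimension vector $\beta$
\cite{ST}. This variety is projective of pure dimension $r$. Its
tautological bundles $U_j$ are subbundles of the trivial bundles with
fibers $(I_\lambda)_j$.

(b) The irreducible components of $\fL(\beta,\lambda)$ correspond to
the elements of $B(\lambda)$ of weight $\kappa$. The value of
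$\varepsilon_j$ on a component is the dimension at the vertex $j$ of
the top of a general member $U$ \cite{Saito}.

(c) The direct sum over all $\beta$ of the homology groups
$H_*(\fL(\beta,\lambda),\C)$ is a graded $\g[z]$-module
\cite{Varagnolo}. It is isomorphic to the local Weyl module \cite{KN},
and hence to $D(\lambda)$ \cite{FL}. The part of weight $\kappa$ and
degree $m$ is $H_{2(r-m)}(\fL(\beta,\lambda),\C)$. Up to the
substitution $z\mapsto-z$, the element $\alpha_j\otimes z^m$, for
$m\ge1$, acts by cap product with
\[
m!\,\ch_m\Bigl(-2U_j+\sum_{i\text{ adjacent to }j}U_i\Bigr).
\]

\begin{lem}
There is a $k\in G$ which satisfies \eqref{eq:coef}.
\end{lem}

\begin{proof}
Put $\cV=\bigoplus_jU_j^{\oplus\mu_j}$. By \ref{quiver}(c),
$\mu\otimes z^m$ acts on $H_*(\fL(\beta,\lambda),\C)$ by
$-m!\,\ch_m(\cV)$ for $m\ge1$. Therefore
\[
(1-z)^\mu=\exp\Bigl(-\sum_{m\ge1}\mu\otimes z^m/m\Bigr)
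\]
acts by the total Segre class $c(\cV)^{-1}$, up to a sign in each
degree. The functional $\pi_\kappa$ is a nonzero multiple of the degree
map on $H_0$. The vectors $kv_\lambda$ span $V(\lambda)$, whose weight
space of weight $\kappa$ is spanned by the classes of the components of
$\fL(\beta,\lambda)$. It is thus enough to find a component $Z$ with
\[
\int_Zc(\cV)^{-1}\ne0 .
\]

Since $V(\nu)$ occurs in $V(\lambda)\otimes V(\mu)$, some element of
$B(\lambda)$ of weight $\kappa$ has $\varepsilon_j\le\mu_j$ for all
$j$. Let $Z$ be the corresponding component. By \ref{quiver}(b), a
general $U\in Z$ is a quotient of $P_\mu$. If $\beta=0$ then $Z$ is a
point and there is nothing to prove. Otherwise $\cV\ne0$.

The fiber of $\cV$ at $U$ is $\Hom_\Pi(P_\mu,U)$, a subspace of
$\Hom_\Pi(P_\mu,I_\lambda)$. Consider the induced map
\[
\PP(\cV|_Z)\longrightarrow\PP\bigl(\Hom_\Pi(P_\mu,I_\lambda)\bigr).
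\]
At a general point $(U,f)$ of the source, $f$ maps $P_\mu$ onto $U$, so
$U$ is determined by $f$. The map is therefore birational onto its
image. Up to sign, $\int_Zc(\cV)^{-1}$ is the degree of that image, and
so it is not zero.
\end{proof}

By \ref{cell}, this completes the proof of Proposition
\ref{prop:converse}.

\end{document}
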